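\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\newcommand{\dfn}[1]{\textit{\textbf{#1}}}
\newcommand{\pf}[1][Proof]{\medbreak\noindent{\it #1.}\enspace}
\newcommand{\Qed}{\hfill$\dashv$\medbreak}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbf E}
\newcommand{\K}{\mathcal K}
\newcommand{\Lip}{\mathcal L}
\newcommand{\U}{\mathcal U}
\newcommand{\bA}{\boldsymbol A}
\newcommand{\bB}{\boldsymbol B}
\newcommand{\bK}{\boldsymbol K}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\GH}{\widehat{\Gamma/H}}
\newcommand{\res}{\mathord{\upharpoonright}}

\begin{document}
\title{\bf Generic Orbits and Unique Ergodicity of Polish Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
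\maketitle

\begin{abstract}
We show that a Polish group is uniquely ergodic if and only if it has an
extremely amenable closed subgroup whose coset space is uniformly
equidistributed. The main step is a dichotomy for amenable Polish groups: if
some minimal flow has no comeager orbit, then the universal minimal flow has
$2^{2^{\aleph_0}}$ ergodic measures. For automorphism groups, it follows that
unique ergodicity always comes from a structural Ramsey theorem together with
a quantitative expansion property. We deduce that the infinite-dimensional
symplectic, orthogonal and unitary groups over finite fields are not uniquely
ergodic. To our knowledge, they are the first amenable oligomorphic groups
shown to fail unique ergodicity.
\end{abstract}

\section{Introduction}
\subsection{Random Colorings}

Suppose that the $k$-tuples of finite graphs are to be colored according to
rules that pass to induced subgraphs. Certain patterns may then be impossible
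to avoid. Do the unavoidable patterns also have well-defined frequencies?

To formulate this, let $\K$ be a Fra\"{\i}ss\'e class of finite structures.
A \dfn{coloring scheme} assigns to each $\bA\in\K$ a non-empty set of maps
$A^k\to\{0,1\}$, called admissible, so that admissible colorings pull back to
admissible colorings under embeddings. The scheme is \dfn{minimal} if it
contains no smaller scheme. By compactness, this says that each admissible
coloring of each $\bA$ occurs inside every admissible coloring of some $\bB$.
A \dfn{consistent random coloring} is a family of probability measures, one on
the admissible colorings of each $\bA$, that is preserved by pull-backs.

For example, linear orderings form a minimal scheme for graphs. Angel, Kechris
and Lyons \cite{AKL} proved that it has only one consistent random coloring.
Their results imply the same for every minimal scheme for graphs, uniform
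hypergraphs, rational metric spaces, and vector spaces over a finite field.
Further uniqueness theorems were found by Pawliuk and Soki\'c \cite{PS} and by
Jahel and Tsankov \cite{JT}. The classes just listed are \dfn{Hrushovski
classes}: each member lies in a member to whose automorphisms all of its
partial automorphisms extend. This property guarantees that consistent random
colorings exist. We show that it does not guarantee uniqueness, even for the
classical geometries.

\begin{thm}\label{t.classical}
Let $\bK$ be a non-degenerate symplectic, orthogonal or unitary space of
countably infinite dimension over a finite field, and let $\K$ be its age.
Although $\bK$ is $\omega$-categorical and $\K$ is a Hrushovski class, some
minimal coloring scheme for $\K$ has more than one consistent random coloring.
\end{thm}

The finite part of the proof is in Section~\ref{s.weights}. The rest follows
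from a theorem about arbitrary Polish groups, to which we now turn.

\subsection{Unique Ergodicity}

Let $\Gamma$ be a Polish group. A \dfn{flow} is a continuous action of
$\Gamma$ on a non-empty compact Hausdorff space, and it is \dfn{minimal} if
all orbits are dense. The \dfn{universal minimal flow} $M(\Gamma)$ is the
minimal flow that maps onto all others. By a measure we mean a regular Borel
probability measure, and by an ergodic measure an extreme point of the set of
invariant ones. The group is \dfn{amenable} if every flow has an invariant
measure, \dfn{extremely amenable} if every flow has a fixed point, and
\dfn{uniquely ergodic} if every minimal flow has exactly one invariant
measure. The last property can be checked on $M(\Gamma)$
\cite[Proposition 8.1]{AKL}. Finally, $\Gamma$ has the \dfn{generic point
property} if every minimal flow has a comeager orbit.

Angel, Kechris and Lyons asked whether metrizability of $M(\Gamma)$ implies
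the generic point property and, for amenable $\Gamma$, unique ergodicity. The
first implication was proved by Zucker \cite{Z2} for automorphism groups and
by Ben Yaacov, Melleray and Tsankov \cite{BMT} in general. We do not settle
the second here. Our subject is the question of which groups are uniquely
ergodic when nothing is assumed about $M(\Gamma)$. Weiss \cite{W} showed that
countably infinite discrete groups never are, and Jahel and Zucker \cite{JZ}
extended this to non-compact locally compact Polish groups. These results turn
out to be instances of a general dichotomy.

\begin{thm}\label{t.dich}
Let $\Gamma$ be an amenable Polish group without the generic point property.
Then $M(\Gamma)$ has $2^{2^{\aleph_0}}$ ergodic measures, and some metrizable
minimal flow has $2^{\aleph_0}$ ergodic measures. In particular, every
uniquely ergodic Polish group has the generic point property.
\end{thm}

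This leads to a necessary and sufficient condition. Fix a compatible
right-invariant metric $d\le1$ on $\Gamma$. For a closed subgroup $H$, give
$\Gamma/H$ the metric $d(gH,g'H):=\inf_{h\in H}d(gh,g')$. The action of
$\Gamma$ extends continuously to the completion $\GH$. For measures on $\GH$,
put
\[
W(\nu,\nu'):=\sup\Big\{\Big|\int f\,d\nu-\int f\,d\nu'\Big| \;;\;
f\colon\GH\to[0,1]\text{ is 1-Lipschitz}\Big\}.
\]
This metrizes weak convergence. If $m$ is a finitely supported measure on
$\Gamma$ and $y$ is a point of a $\Gamma$-space, write
$m*y:=\sum_g m(g)\delta_{gy}$. Call $\Gamma/H$ \dfn{uniformly equidistributed}
if there are an invariant measure $\rho$ on $\GH$ and finitely supported
measures $m_n$ on $\Gamma$ with
\[
\lim_{n\to\infty}\ \sup_{y\in\Gamma/H}W(m_n*y,\rho)=0 .
\]

\begin{thm}\label{t.char}
A Polish group $\Gamma$ is uniquely ergodic if and only if it has an extremely
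amenable closed subgroup $H$ such that $\Gamma/H$ is uniformly
equidistributed. In that case, the invariant measure of each minimal flow is
the image of $\rho$ under a continuous equivariant map defined on $\GH$.
\end{thm}

The last sentence bears on \cite[Question 15.3]{AKL}, which asked whether the
unique measure lives on the comeager orbit. Zucker \cite{Z1} showed that it
need not. Theorem~\ref{t.char} shows that it always comes from the completion
of that orbit.

For the automorphism group of a Fra\"{\i}ss\'e limit, extreme amenability of
$H$ is a structural Ramsey theorem \cite{KPT}, and uniform equidistribution is
a form of the quantitative ordering property of \cite{AKL}. These are the two
ingredients from which \cite{AKL} derives unique ergodicity. Thus that method
accounts for every uniquely ergodic automorphism group, once a finite
structure is allowed countably many expansions. In particular, unique
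ergodicity by itself implies a Ramsey theorem (Corollary~\ref{c.ramsey}).

Theorem~\ref{t.dich} is proved in Sections~\ref{s.sep} and~\ref{s.dich}, and
Theorem~\ref{t.char} in Section~\ref{s.supp}. In Section~\ref{s.sin} we
classify the uniquely ergodic groups that have a bi-invariant metric.
Automorphism groups are treated in Section~\ref{s.qep}. In
Section~\ref{s.forms} we prove Theorem~\ref{t.classical}, and
Section~\ref{s.open} lists open problems.

Several ideas are borrowed. The metric that we use on $M(\Gamma)$ comes from
\cite{BMT,Z3}. The construction in Section~\ref{s.dich} is modeled on Oxtoby's
minimal subshift with two ergodic measures \cite{Ox} and on Chou's count of
invariant means \cite{Ch}; see also Pachl \cite{Pa} on uniqueness of invariant
means. Brenner, Hubi\v{c}ka, Jahel and Ne\v{s}et\v{r}il \cite{BHJN} recently
used counts modulo powers of $2$ to show that symplectic and dual pairs of
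spaces over $\F_2$ have infinite Ramsey degrees. Our weights adapt their
colorings. Infinite Ramsey degrees are compatible with the generic point
property \cite{Kw}, so we need an estimate of how often each color occurs.

\section{Weights of Bilinear Forms}\label{s.weights}

Fix a prime $p$. In this section we attach integer-valued functions to a
symmetric bilinear form over $\F_p$ and show that they cannot concentrate on a
residue class. For a function $\psi$ on an abelian group, write
$\Delta_t\psi(s):=\psi(s+t)-\psi(s)$. On $\F_p$, put $\Delta:=\Delta_1$, let
$\mathbf 1_0\colon\F_p\to\Z$ be the indicator of $0$, and define
\[
\phi:=\Delta^{3p-5}\mathbf 1_0,\qquad n_j:=(j-3)(p-1)+2\quad(j\ge3).
\]
The next lemma says that $\phi/p^j$ is a non-classical polynomial of degree
$n_j$ in the sense of \cite{TZ}.

\begin{lem}\label{l.phi}
For $j\ge3$, $n=n_j$ and $t_1,\dots,t_n\in\F_p$, we have
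\[
\Delta_{t_1}\cdots\Delta_{t_n}\phi\equiv(-p)^{j-1}t_1\cdots t_n\pmod{p^j}.
\]
\end{lem}

\pf
Since $(1+\Delta)^p=1$, we have $\Delta^p=-p(1+\Delta Q)\Delta$ for some
$Q\in\Z[\Delta]$. Therefore
\[
\Delta^n\phi=\Delta^{j(p-1)}\mathbf 1_0
=(-p)^{j-1}(1+\Delta Q)^{j-1}\Delta^{p-1}\mathbf 1_0 .
\]
Modulo $p$, the operator $\Delta^{p-1}$ is the sum of all translations, so
$\Delta^{p-1}\mathbf 1_0\equiv1$. Hence $\Delta^n\phi$ is congruent to the
constant $(-p)^{j-1}$ modulo $p^j$. Finally, for $0\le t<p$ we have
$\Delta_t=(1+\Delta)^t-1\in(t+\Delta\Z[\Delta])\Delta$, and $\Delta$
annihilates constants.
\Qed

Let $B$ be a finite vector space over $\F_p$ with a symmetric bilinear form
$\omega$. A \dfn{weight} on $B$ is a function
\[
w(v)=\sum_{i=1}^N\phi\big(\xi_i(v)\big),\qquad\text{where }\xi_i\in B^*
\text{ and }\omega=\sum_{i=1}^N\xi_i\otimes\xi_i .
\]
The $\xi_i$ may repeat or vanish. Weights exist, because the forms
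$\xi\otimes\xi$ span the symmetric forms and scalars in $\F_p$ can be obtained
by repetition. The restriction of a weight to a subspace is a weight.

\begin{thm}\label{t.spread}
For every $k\ge3$ there is $R=R(p,k)$ with the following property. If $\omega$
has rank greater than $R$, then for every weight $w$ and every $a\in\Z$, the
proportion of $v\in B$ with $w(v)\equiv a\pmod{p^k}$ is at most $2p^{2-k}$.
\end{thm}

The \dfn{bias} of an $n$-linear form $T$ on $B$ is the probability that
$T(h_1,\dots,h_{n-1},\cdot)=0$ for independent uniform $h_i\in B$. We use the
following theorem of Bhowmick and Lovett \cite{BL}; polynomial bounds are due
to Janzer \cite{Ja} and Mili\'cevi\'c \cite{Mi}.

\begin{thm}\label{t.bias}
For $n\ge2$ and $\delta>0$ there is $r=r(p,n,\delta)$ such that every
$n$-linear form over $\F_p$ of bias at least $\delta$ is a sum of at most $r$
products $T'(h_i\,;\,i\in I)\,T''(h_i\,;\,i\notin I)$ of multilinear forms,
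where $\emptyset\ne I\subsetneq\{1,\dots,n\}$ may depend on the summand.
\end{thm}

\pf[Proof of Theorem \ref{t.spread}]
Write $e(x):=e^{2\pi ix}$. The proportion in question equals
\[
p^{-k}\sum_{b\bmod p^k}e(-ab/p^k)\,\E_v\,e\big(bw(v)/p^k\big).
\]
Suppose that it exceeds $2p^{2-k}$. The $p^2$ terms with $p^{k-2}\mid b$
contribute at most $p^{2-k}$. So there are $j\in[3,k]$ and $c$ prime to $p$
with $|\E_v\,e(cw(v)/p^j)|\ge p^{2-k}$. Put $n:=n_j$ and
$T:=\sum_i\xi_i^{\otimes n}$. By $n$ applications of the Cauchy--Schwarz
inequality and Lemma~\ref{l.phi},
\[
p^{(2-k)2^n}\le\E_{v,h_1,\dots,h_n}\,
e\big(c\,\Delta_{h_1}\cdots\Delta_{h_n}w(v)/p^j\big)
=\E_{h_1,\dots,h_n}\,e\big({\pm c}\,T(h_1,\dots,h_n)/p\big).
\]
The right-hand side is the bias of $T$. By Theorem~\ref{t.bias},
$T=\sum_{l\le r}T'_lT''_l$ with $r$ bounded in terms of $p$ and $k$. Name the
factors so that $T'_l$ does not involve $h_n$.

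Since $n-1\equiv1\pmod{p-1}$, we have $T(h,\dots,h,v)=\omega(h,v)$. Thus every
common zero of the polynomials $h\mapsto T'_l(h,\dots,h)$ lies in the radical
of $\omega$. These polynomials have degree less than $n$ and vanish at $0$. By
Warning's second theorem \cite{Wa}, their common zeros form a proportion at
least $p^{-rn}$ of $B$. Hence $\omega$ has rank at most $rn$.
\Qed

\section{Separation in the Universal Minimal Flow}\label{s.sep}

In this section and the next two, $\Gamma$ is a Polish group, $X:=M(\Gamma)$,
and $V_\epsilon:=\{g\;;\;d(g,1)<\epsilon\}$ for $0<\epsilon\le1$. Note that
$V_\epsilon=V_\epsilon^{-1}$. Let $\Lip$ be the set of continuous
$f\colon X\to[0,1]$ such that $|f(gx)-f(x)|\le d(g,1)$ for all $g$ and $x$.
Lemma~\ref{l.sep} and Proposition~\ref{p.generic} are essentially contained in
\cite{BMT,Z3}; we include proofs of the forms that we need.

\begin{lem}\label{l.sep}
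If $O_0,O_1\subseteq X$ are open and $V_\epsilon O_0\cap O_1=\emptyset$, then
some $f\in\Lip$ equals $0$ on $O_0$ and $\epsilon$ on $O_1$.
\end{lem}

\pf
We may assume that $O_0\ne\emptyset$. Let $S$ be the greatest ambit, that is,
the compactification of $\Gamma$ by the bounded $d$-uniformly continuous
functions. Fix $x_0\in X$ and extend $g\mapsto gx_0$ to $\pi\colon S\to X$. By
universality there is a continuous equivariant $\iota\colon X\to S$. Every
endomorphism of the universal minimal flow is an automorphism (see
\cite[Section 1 and Appendix 1]{KPT} or \cite{Z2}), so we may arrange that
$\pi\circ\iota$ is the identity.

Put $E_i:=\{g\;;\;gx_0\in O_i\}$. If $h\in E_0$ and $g\in E_1$, then
$gh^{-1}\notin V_\epsilon$, so $d(g,h)\ge\epsilon$. The function
$\psi(g):=\min\{\epsilon,d(g,E_0)\}$ extends continuously to $S$ and satisfies
$|\psi(gs)-\psi(s)|\le d(g,1)$. Since $E_i$ is dense in the open set
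$\pi^{-1}(O_i)$, the function $f:=\psi\circ\iota$ is as required.
\Qed

By continuity of the action, the lemma shows that $\Lip$ separates points.
Define
\[
\partial(x,y):=\sup_{f\in\Lip}|f(x)-f(y)|,\qquad
B(x,\epsilon):=\{y\;;\;\partial(x,y)\le\epsilon\}.
\]
Then $\partial$ is a metric whose topology refines that of $X$. Topological
terms will always refer to the compact topology, in which the balls
$B(x,\epsilon)$ are closed. The definition of $\Lip$ gives
\begin{equation}\label{e.ball}
\bigcap\big\{\overline{V_\epsilon O}\;;\;O\ni x\text{ open}\big\}
\subseteq B(x,\epsilon).
\end{equation}

Call a non-empty open set $O$ in a $\Gamma$-space \dfn{$\epsilon$-small} if
$V_\epsilon O_0\cap O_1\ne\emptyset$ for all non-empty open
$O_0,O_1\subseteq O$. We use Rosendal's criterion \cite[Proposition 3.2]{BMT}:
a Polish $\Gamma$-space with a dense orbit has a comeager orbit provided that,
for every $\epsilon$, every non-empty open set contains an $\epsilon$-small
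set.

\begin{pro}\label{p.generic}
Suppose that for every $\epsilon>0$, some ball $B(x,\epsilon)$ has non-empty
interior. Then $\Gamma$ has the generic point property.
\end{pro}

\pf
By Lemma~\ref{l.sep}, a non-empty open set of $\partial$-diameter less than
$\epsilon$ is $\epsilon$-small. By \eqref{e.ball}, an $\epsilon$-small set has
$\partial$-diameter at most $\epsilon$. In particular, $\eta$-small sets exist
for every $\eta$.

Let $N\subseteq X$ be non-empty and open. By minimality, finitely many
translates $g_iN$ cover $X$. Choose $\eta$ with
$g_i^{-1}V_\eta g_i\subseteq V_\epsilon$ for all $i$, and let $O$ be
$\eta$-small. Then $O$ meets some $g_iN$, and $g_i^{-1}O\cap N$ is
$\epsilon$-small. It follows that the set $Y$ of points that have an
$\epsilon$-small neighborhood for every $\epsilon$ is a dense $G_\delta$. The
same conjugation shows that $Y$ is invariant.

On $Y$, the metric $\partial$ induces the relative topology. The space $Y$ is
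separable, since its orbits are dense. It is completely metrizable, being a
metrizable $G_\delta$ in a compact Hausdorff space. Since $Y$ is dense and
invariant, the trace on $Y$ of an $\epsilon$-small set is $\epsilon$-small in
$Y$. By Rosendal's criterion, some orbit is comeager in $Y$, and hence in $X$.
By \cite[Corollary 14.2]{AKL}, every minimal flow then has a comeager orbit.
\Qed

\section{A Dichotomy for Amenable Groups}\label{s.dich}

Although $X$ need not be metrizable, invariant measures on it can be obtained
from a single sequence of averages.

\begin{lem}\label{l.folner}
If $\Gamma$ is amenable, there are finitely supported measures $m_n$ on
$\Gamma$ such that for every sequence $x_n\in X$, every weak$^*$ cluster point
of $m_n*x_n$ is invariant.
\end{lem}

\pf
Let $h_1,h_2,\dots$ be dense in $\Gamma$. By the F{\o}lner criterion of
Schneider and Thom \cite[Theorem 3.2]{ST}, there is a finitely supported $m_n$
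with
\[
\Big|\sum_gm_n(g)\big(\psi(h_ig)-\psi(g)\big)\Big|\le1/n
\]
for all $i\le n$ and all 1-Lipschitz $\psi\colon(\Gamma,d)\to[0,1]$. For
$f\in\Lip$, this applies to $\psi(g):=f(gx_n)$. So every cluster point $\nu$
satisfies $\int f(h_ix)\,d\nu(x)=\int f\,d\nu$. The span of $\Lip$ is an
algebra that contains the constants and separates points, so it is dense in
$C(X)$. Thus $\nu$ is invariant under every $h_i$, and by continuity under
$\Gamma$.
\Qed

\pf[Proof of Theorem \ref{t.dich}]
By Proposition~\ref{p.generic}, there is $\epsilon$ such that all balls of
radius $2\epsilon$ are nowhere dense. Put $V:=V_\epsilon$. Fix an invariant
measure $\mu$ on $X$, and take $m_n$ from Lemma~\ref{l.folner}.

Call a point $x$ \dfn{light} if $\mu\big(B(x,\epsilon)\big)=0$. Take a maximal
family of pairwise disjoint balls $B(z_j,\epsilon)$ of positive measure. It is
countable, and every point that is not light lies in some $B(z_j,2\epsilon)$.
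So the light points form a comeager set. If $x$ is light, then
\begin{equation}\label{e.light}
\inf\big\{\mu(\overline{VO})\;;\;O\ni x\text{ open}\big\}=0 .
\end{equation}
This follows from \eqref{e.ball}, because a regular measure is continuous
along downward directed families of compact sets.

We now choose points $x_n$ and open sets $O_n$ for $n\ge1$ such that, with
$\nu_n:=m_n*x_n$,
\begin{enumerate}
\item[(i)] $\mu(\overline{VO_n})<2^{-n-2}$;
\item[(ii)] $O_n\cap\overline{VO_j}=\emptyset$ for $j<n$;
\item[(iii)] $\nu_n(O_n)>3/4$.
\end{enumerate}
Given the earlier choices, put $C:=\bigcup_{j<n}\overline{VO_j}$, a closed set
with $\mu(C)<1/4$. The function $x\mapsto(m_n*x)(C)$ is upper semicontinuous,
and its $\mu$-integral is $\mu(C)$ by invariance. Hence it is less than $1/4$
on a non-empty open set. In that set, choose $x_n$ so that $gx_n$ is light for
each of the finitely many $g$ in the support of $m_n$. Let $O_n$ be a union of
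neighborhoods of those points $gx_n$ that lie outside $C$. By \eqref{e.light},
these neighborhoods can be taken so that (i) and (ii) hold. The choice of
$x_n$ gives (iii).

For $S\subseteq\N:=\{1,2,\dots\}$, put $O_S:=\bigcup_{n\in S}O_n$. By (ii) and
the symmetry of $V$, we have $VO_{\N\setminus S}\cap O_S=\emptyset$. So
Lemma~\ref{l.sep} gives $f_S\in C(X)$ that equals $1$ on $O_S$ and $0$ on
$O_{\N\setminus S}$. For a non-principal ultrafilter $\U$ on $\N$, define
\[
Z_\U:=\bigcap_{S\in\U}\overline{O_S},\qquad\nu_\U:=\lim_{n\to\U}\nu_n .
\]
The functions $f_S$ show that the closed sets $Z_\U$ are pairwise disjoint.
The measure $\nu_\U$ is invariant by Lemma~\ref{l.folner}. By (iii),
$\nu_\U(\overline{O_S})\ge3/4$ for all $S\in\U$, whence
$\nu_\U(Z_\U)\ge3/4$.

The map $\nu\mapsto\nu(Z_\U)$ is affine and upper semicontinuous on the
compact convex set of invariant measures, so it attains its maximum at an
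extreme point. Thus some ergodic measure gives $Z_\U$ mass at least $3/4$.
Different ultrafilters yield different measures, so there are at least
$2^{2^{\aleph_0}}$ ergodic measures. There are no more, since $X$ is separable
and hence $|C(X)|\le2^{\aleph_0}$.

For the metrizable flow, choose $S_1,S_2,\ldots\subseteq\N$ so that every
finite intersection of sets $S_j$ or their complements, with distinct indices,
is infinite. The translates of the $f_{S_j}$ generate a separable closed
unital subalgebra of $C(X)$, which defines a metrizable factor $X'$. For
$\sigma\in\{0,1\}^\N$, let $Z_\sigma\subseteq X'$ be the closed set on which
$f_{S_j}=\sigma_j$ for all $j$. There is a non-principal $\U$ that contains
$S_j$ exactly when $\sigma_j=1$, and the image of $\nu_\U$ gives $Z_\sigma$
mass at least $3/4$. The sets $Z_\sigma$ are disjoint, so the preceding
argument gives $2^{\aleph_0}$ ergodic measures on $X'$.
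\Qed

\section{The Support of the Unique Measure}\label{s.supp}

To prove Theorem~\ref{t.char}, we use the following theorem of Zucker
\cite{Z3}. The metrizable case is due to Melleray, Nguyen Van Th\'e and
Tsankov \cite{MNT}.

\begin{thm}\label{t.zucker}
If $M(\Gamma)$ has a comeager orbit, then $M(\Gamma)$ is the Samuel
compactification of $\Gamma/H$ for some extremely amenable closed subgroup
$H$. That is, $\Gamma/H$ embeds equivariantly in $M(\Gamma)$, and restriction
identifies $C\big(M(\Gamma)\big)$ with the bounded uniformly continuous
functions on $\Gamma/H$.
\end{thm}

\pf[Proof of Theorem \ref{t.char}]
Suppose first that $H$ is extremely amenable and that $\Gamma/H$ is uniformly
equidistributed. Any minimal flow $X'$ has an $H$-fixed point $x_0$. The map
$gH\mapsto gx_0$ is uniformly continuous, so it extends to a continuous
equivariant map $\pi\colon\GH\to X'$. Then $\pi_*\rho$ is invariant. For every
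sequence $y_n\in\Gamma/H$, the measures $m_n*y_n$ converge weakly to $\rho$.
Hence for $f\in C(X')$,
\[
\sum_gm_n(g)f(gx)\longrightarrow\int f\,d\pi_*\rho
\]
uniformly on the dense orbit $\Gamma x_0$, and so uniformly on $X'$.
Integrating against any invariant measure shows that this measure is
$\pi_*\rho$.

Conversely, suppose that $\Gamma$ is uniquely ergodic, and let $\mu$ be the
invariant measure on $X$. By Theorem~\ref{t.dich}, we may take $H$ as in
Theorem~\ref{t.zucker}. Take $m_n$ from Lemma~\ref{l.folner}. For any
$y_n\in\Gamma/H$, the only cluster point of $m_n*y_n$ is $\mu$. Therefore
\begin{equation}\label{e.conv}
\int f\,d(m_n*y_n)\longrightarrow\int f\,d\mu
\end{equation}
for every bounded uniformly continuous $f$ on $\Gamma/H$.

Put $\nu_n:=m_n*H$, where $H$ is the trivial coset. We claim that for each
$\epsilon>0$, some finite subset of $\Gamma/H$ has an $\epsilon$-neighborhood
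of $\nu_n$-measure at least $1-\epsilon$ for all $n$. Suppose not. Applying
the failure repeatedly to the union of the supports of $\nu_1,\dots,\nu_{n_k}$,
we obtain $n_1<n_2<\cdots$ and finite sets $F_k$, at pairwise distance at
least $\epsilon$, with $\nu_{n_k}(F_k)>\epsilon$. Choose disjoint infinite
sets $S_1,\dots,S_N\subseteq\N$ with $N>1/\epsilon$, and put
\[
f_i(y):=\max\Big\{0,\ 1-\frac2\epsilon\,
d\Big(y,\bigcup_{k\in S_i}F_k\Big)\Big\}.
\]
These functions are Lipschitz and $\sum_if_i\le1$. But \eqref{e.conv}, read
along $(n_k)_{k\in S_i}$, gives $\int f_i\,d\mu\ge\epsilon$ for every $i$.
This contradiction proves the claim.

Since $\GH$ is complete and separable, the claim shows that $(\nu_n)$ is
tight. By Prokhorov's theorem, a subsequence converges weakly to a measure
$\rho$ on $\GH$. By \eqref{e.conv}, $\rho$ and $\mu$ give the same integral to
every bounded uniformly continuous function. So $\rho$ is invariant, and
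\eqref{e.conv} says that $W(m_n*y_n,\rho)\to0$ for every sequence $y_n$. This
is uniform equidistribution.
\Qed

\section{Locally Compact Groups and Bi-invariant Metrics}\label{s.sin}

We first recover, with a count of the measures, the theorems of Weiss and of
Jahel and Zucker.

\begin{cor}
The universal minimal flow of a non-compact, locally compact, amenable Polish
group has $2^{2^{\aleph_0}}$ ergodic measures.
\end{cor}

\pf
Otherwise, Theorems~\ref{t.dich} and~\ref{t.zucker} apply. The subgroup $H$ is
locally compact and extremely amenable, hence trivial by Veech's theorem
\cite{V}. So the greatest ambit is minimal. But then finitely many translates
of a non-zero, non-negative, compactly supported continuous function have a
positive sum everywhere, which forces $\Gamma$ to be compact.
\Qed

Compact groups and extremely amenable groups are uniquely ergodic for
immediate reasons. Among groups with a bi-invariant metric, which include all
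abelian Polish groups, these two reasons account for every example.

\begin{cor}
A Polish group with a compatible bi-invariant metric is uniquely ergodic if
and only if it has an extremely amenable closed normal subgroup with compact
quotient.
\end{cor}

\pf
Such a subgroup acts trivially on every minimal flow, since its fixed points
form a subflow. This gives one direction.

For the other, take $d$ bi-invariant, and take $H$ and $\rho$ as in the second
half of the proof of Theorem~\ref{t.char}. Then $\Gamma$ acts on $\GH$ by
isometries. All $\epsilon$-balls centered in $\Gamma/H$ have the same
$\rho$-measure, which is positive by separability. So $\GH$ is totally
bounded, hence compact, and it equals $M(\Gamma)$. The closure $K$ of the
image of $\Gamma$ in the isometry group of $\GH$ is a compact metrizable
group. It is a minimal flow that maps onto $M(\Gamma)$ by evaluation at the
trivial coset, so this map is an isomorphism. Hence $H$ is the kernel of
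$\Gamma\to K$. Since $M(\Gamma)$ has a comeager orbit, the image of $\Gamma$
is a comeager subgroup of $K$, and so it is all of $K$. By the open mapping
theorem, $\Gamma/H\cong K$.
\Qed

\section{A Quantitative Expansion Property and Unique Ergodicity}\label{s.qep}

Let $\K$ be a Fra\"{\i}ss\'e class with limit $\bK$, let $\Gamma:=\Aut(\bK)$,
and let $H$ be a closed subgroup. An \dfn{expansion} of $\bA\in\K$ is an
$H$-orbit of embeddings $\bA\to\bK$. Write $E(\bA)$ for the countable set of
expansions. These correspond to the expansions of $\bA$ in the
Fra\"{\i}ss\'e class obtained by naming the $H$-orbits of tuples. By
\cite{KPT}, $H$ is extremely amenable exactly when that class has the Ramsey
property and consists of rigid structures.

Each embedding $e\colon\bA\to\bB$ induces a restriction map
$e^*\colon E(\bB)\to E(\bA)$. A \dfn{consistent random expansion} is a family
of probability measures $\rho_{\bA}$ on the sets $E(\bA)$ such that every
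$e^*$ carries $\rho_{\bB}$ to $\rho_{\bA}$. We say that $H$ has the
\dfn{quantitative expansion property} if there is such a family for which the
following holds. For all $\bA\in\K$ and $\epsilon>0$, there are $\bB\in\K$ and
a random embedding $e\colon\bA\to\bB$ such that, for every $s\in E(\bB)$, the
law of $e^*s$ is within $\epsilon$ of $\rho_{\bA}$ in total variation.

For order expansions, this is the quantitative ordering property of
\cite{AKL}, with weights on the embeddings and with consistency required.
Theorem 13.3 of \cite{AKL} shows that property to be equivalent to unique
ergodicity for Hrushovski classes that are already known to have a Ramsey
order expansion with the ordering property. We can now drop both assumptions.

\begin{thm}\label{t.qep}
The group $\Aut(\bK)$ is uniquely ergodic if and only if it has an extremely
amenable closed subgroup with the quantitative expansion property.
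\end{thm}

\pf
By Theorem~\ref{t.char}, it suffices to check that the quantitative expansion
property is uniform equidistribution. Let $\bA_0\subseteq\bA_1\subseteq\cdots$
be finite substructures with union $\bK$. Take $d(g,g'):=2^{-n}$, where $n$ is
least such that $g^{-1}$ and $g'^{-1}$ differ on $A_n$. The map
$gH\mapsto(H\cdot g^{-1}\res A_n)_n$ identifies $\GH$ with
$\varprojlim E(\bA_n)$, where two sequences that first differ at $n$ have
distance $2^{-n}$. Invariant measures on this space are exactly the consistent
random expansions.

If $\tau_n$ is the total variation distance between the $n$th marginals of
$\nu$ and $\nu'$, then
\[
2^{-n}\tau_n\le W(\nu,\nu')\le\tau_n+2^{-n}.
\]
Now let $m$ be finitely supported, let $\gamma$ have law $m$, and let $\bB$ be
a finite substructure containing every value of $\gamma^{-1}A_n$. The $n$th
marginal of $m*gH$ is the law of $e^*s$, where $e:=\gamma^{-1}\res A_n$ and
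$s:=H\cdot g^{-1}\res B$. By ultrahomogeneity, every random embedding
$\bA_n\to\bB$ and every $s\in E(\bB)$ arise in this way. Thus uniform
equidistribution is equivalent to the required property for all the $\bA_n$.
Composing with a fixed embedding $\bA\to\bA_n$ gives it for every $\bA\in\K$.
\Qed

In particular, unique ergodicity makes Ramsey degrees finite once a small
proportion of the embeddings is discarded.

\begin{cor}\label{c.ramsey}
Suppose that $\Aut(\bK)$ is uniquely ergodic. For all $\bA\in\K$ and
$\epsilon>0$ there is an integer $t$ with the following property. For every
$\bB\in\K$ and every finite coloring $c$ of the embeddings $\bA\to\bK$, there
are an embedding $j\colon\bB\to\bK$ and a set of at most $t$ colors that
contains $c(j\circ e)$ for all but a proportion $\epsilon$ of the embeddings
$e\colon\bA\to\bB$.
\end{cor}

\pf
Take $H$ and $\rho$ from Theorem~\ref{t.qep}. Choose a finite
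$F\subseteq E(\bA)$ with $\rho_{\bA}(F)\ge1-\epsilon$, and put $t:=|F|$.
Averaging over $\rho_{\bB}$, we find $s\in E(\bB)$ such that $e^*s\in F$ for a
proportion at least $1-\epsilon$ of the $e$. The closure of the $H$-orbit of
$c$ contains an $H$-invariant coloring. Hence for some $j\in s$, the color
$c(j\circ e)$ depends only on $e^*s$.
\Qed

\section{Hrushovski Structures with Bilinear Forms}\label{s.forms}

We now combine Theorems~\ref{t.dich} and~\ref{t.spread}. A bilinear form has
\dfn{infinite rank} if its restrictions to finite-dimensional subspaces have
unbounded rank.

\begin{thm}\label{t.forms}
Let $\Gamma$ be an amenable Polish group. Suppose that an open subgroup $U$
acts continuously and linearly, with finitely many orbits, on a countable
discrete vector space $V$ over $\F_p$, preserving a symmetric bilinear form of
infinite rank. Then $\Gamma$ does not have the generic point property, and so
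$M(\Gamma)$ has $2^{2^{\aleph_0}}$ ergodic measures.
\end{thm}

\pf
Let $P:=\Gamma\times_UV$ be the induced $\Gamma$-set. It is a countable
disjoint union of copies of $V$, one for each coset of $U$, and $\Gamma$
permutes these copies by linear isometries. Let $\Z_p$ denote the $p$-adic
integers. Let $Z$ be the set of $z\in\Z_p^P$ such that, for every finite
subspace $B$ of one of the copies and every $k$, the restriction $z\res B$ is
congruent modulo $p^k$ to a weight on $B$. This set is closed and invariant.
It is non-empty by compactness, since weights exist and restrict to weights.
Let $Y\subseteq Z$ be a minimal subflow and $\mu$ an invariant measure on $Y$.
By minimality, $\mu$ has full support.

Suppose that some orbit $\Gamma y$ is comeager in $Y$. For $v\in V$, the
stabilizer $\Gamma_v$ has countable index, so $\Gamma_vy$ is not meager. The
closed set $\{z\in Y\;;\;z(v)=y(v)\}$ contains $\Gamma_vy$, and therefore has
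non-empty interior and positive measure. Thus the law of $z(v)$ under $\mu$
has an atom. This law depends only on the $U$-orbit of $v$. Let $q$ be the
number of orbits, and choose $\delta>0$ so that each of these laws has an atom
of mass at least $\delta$.

Choose $k\ge3$ with $2p^{2-k}<\delta/q$, and then a finite subspace
$B\subseteq V$ on which the form has rank greater than $R(p,k)$. Some orbit
contains a proportion at least $1/q$ of $B$. Let $a$ be an atom of mass at
least $\delta$ for that orbit. The expected proportion of $v\in B$ with
$z(v)=a$ is at least $\delta/q$, so some $z\in Y$ attains at least this
proportion. Since $z\res B$ is congruent to a weight modulo $p^k$, this
contradicts Theorem~\ref{t.spread}. Hence $Y$ has no comeager orbit, and
Theorem~\ref{t.dich} applies.
\Qed

\begin{cor}\label{c.interp}
Let $\bK$ be a countable $\omega$-categorical structure that interprets, with
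parameters, vector spaces $V_1,V_2$ over $\F_p$ and a bilinear map
$\beta\colon V_1\times V_2\to\F_p$ of infinite rank. Then $\Aut(\bK)$ is not
uniquely ergodic. If it is amenable, its universal minimal flow has
$2^{2^{\aleph_0}}$ ergodic measures.
\end{cor}

\pf
We may assume amenability. The stabilizer of the parameters is open and has
finitely many orbits on $V_1\oplus V_2$. It preserves the symmetric form
$\big((u,v),(u',v')\big)\mapsto\beta(u,v')+\beta(u',v)$, which has infinite
rank.
\Qed

This applies, for example, to the dual pairs of \cite{BHJN}, whose
automorphism group is shown there to be amenable.

\pf[Proof of Theorem \ref{t.classical}]
Every finite subspace of $\bK$ lies in a finite non-degenerate subspace $B$.
By Witt's theorem, every isometry between subspaces of $B$ extends to $B$, and
then to $\bK$ by the identity on $B^\perp$. Hence $\K$ is a Hrushovski class
and $\bK$ is ultrahomogeneous and $\omega$-categorical. Moreover,
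$\Gamma:=\Aut(\bK)$ has a dense increasing union of finite subgroups, so it is
amenable.

Compose the form (the polar form, in the orthogonal case) with the trace to
the prime field. The result is $\F_p$-bilinear and non-degenerate. By
Corollary~\ref{c.interp}, $M(\Gamma)$ has two distinct invariant measures.
Since $M(\Gamma)$ is zero-dimensional, they differ on some clopen set $N$,
which is fixed by the stabilizer of some tuple $\bar a\in K^k$. To
$x\in M(\Gamma)$, assign the coloring of $K^k$ that gives $g\bar a$ the color
$1$ when $x\in gN$, and gives all other tuples the color $0$. This map is
continuous and equivariant, so its image is a minimal subflow of
$\{0,1\}^{K^k}$. Pulling these colorings back to members of $\K$ gives a
minimal coloring scheme. The two measures give two different consistent random
colorings for it.
\Qed

\section{Some Open Problems}\label{s.open}

Theorem~\ref{t.qep} provides countably many expansions of each finite
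structure. By \cite{Z2}, finitely many suffice exactly when the universal
minimal flow is metrizable.

\begin{question}
Let $\bK$ be $\omega$-categorical with $\Aut(\bK)$ uniquely ergodic. Is
$M\big(\Aut(\bK)\big)$ metrizable? Equivalently, can one take $\epsilon=0$ in
Corollary~\ref{c.ramsey}?
\end{question}

The groups in Theorem~\ref{t.forms} lack the generic point property, so their
universal minimal flows are not metrizable. They therefore leave untouched the
$\omega$-categorical case of \cite[Question 15.1]{AKL}.

\begin{question}
Let $\bK$ be an arbitrary $\omega$-categorical structure whose automorphism
group is amenable and has metrizable universal minimal flow. Is this group
uniquely ergodic?
\end{question}

Positive answers to both questions would make unique ergodicity equivalent to
metrizability of the universal minimal flow for amenable oligomorphic groups.

\end{document}
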